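\documentclass[a4paper]{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\CV}{\operatorname{CV}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\FS}{\mathcal{FS}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\bW}{\mathbf{W}}

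\begin{document}

\title{A Borel--Serre theorem for Outer space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We identify the dualising module of $\Out(F_n)$ with the homology of the simplicial boundary $\partial\FS$ of Culler--Vogtmann Outer space, taken with coefficients in its orientation system. We show that this module is also the top homology of the Tits building of $\Q^n$ with coefficients in explicit groups of marked trivalent graphs, and that it is generated by integral apartment classes. The geometric reason is that Outer space, like the Euclidean space of the same dimension, is $(3n-6)$-connected at infinity, and that a homological version of this holds near every face of its boundary. We obtain a Poincar\'e--Lefschetz duality for the pair $(\FS,\partial\FS)$, which expresses commutative graph homology in terms of a single $\Out(F_n)$-module. The argument also gives a short new proof of the Bestvina--Feighn duality theorem.
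\end{abstract}

\section{Introduction}

\subsection{Motivation and main result}

Borel--Serre \cite{BS} proved that $\SL_n(\Z)$ is a virtual duality group, and their proof says what the dualising module is. They attach a boundary to the symmetric space and show that it is homotopy equivalent to the Tits building $T_n$ of $\Q^n$. Poincar\'e--Lefschetz duality then identifies the dualising module with the homology of this boundary, the Steinberg module $\St=\tilde H_{n-2}(T_n;\Z)$.

Let $n\geq 2$ and $G=\Out(F_n)$. Here the role of the symmetric space is played by Outer space $\CV$, the contractible $(3n-4)$-dimensional space of marked metric graphs of Culler--Vogtmann \cite{CV}. It is the complement of a subcomplex $\partial\FS$, its simplicial boundary, in the free splitting complex $\FS$. Excluding graphs with separating edges gives the reduced version $\CV^r=\FS^r\setminus\partial\FS^r$. Bestvina--Feighn \cite{BF} showed that $G$ is a virtual duality group, with dualising module
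\[
D\coloneqq H^{2n-3}(G;\Z G).
\]
Outer space is far from being a manifold, and neither their proof nor the one by Bux--Smillie--Vogtmann \cite{BSV} describes $D$ as the homology of a boundary or of a building.

Several candidates for such a description have been studied. Hatcher--Vogtmann \cite{HV} proposed the free factor complex, but Himes--Miller--Nariman--Putman \cite{HMNP} showed that it does not give the dualising module of $\Aut(F_5)$. Vogtmann \cite{Vo24} identified the boundary of the Bestvina--Feighn bordification, up to homotopy, with $\partial\FS^r$. The analogy with Borel--Serre also motivates the work on $\partial\FS$ by Br\"uck--Gupta \cite{BG} and Br\"uck \cite{Br}. Wade--Wasserman \cite{WW} obtained a resolution of $D$ from the local cohomology of the spine, which lies in the interior of Outer space. How $D$ is related to the boundary is left open both there and by Petersen--Wade \cite[Remark 1.5]{PW}.

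We answer this question. The boundary does compute $D$, provided that orientations are taken into account. For a simplex $\tau$ of $\FS$, let $\CV(\tau)$ be the part of Outer space in the open star of $\tau$, and set
\[
\cO(\tau)\coloneqq H_c^{3n-4}(\CV(\tau);\Z).
\]
This group is generated by the marked trivalent graphs that collapse to $\tau$, subject to IHX relations. We call $\cO$ the \emph{orientation system}, because for a triangulated manifold with boundary the same definition gives the usual local system of orientations. We define $\CV^r(\tau)$ and $\cO^r(\tau)$ in the same way.

There is a similar system on the classical building. View $T_n$ as the complex of flags $\bW=(W_1\subset\dots\subset W_k)$ of proper non-zero subspaces of $H^1(F_n;\Q)$. Each edge of a marked graph determines a cohomology class up to sign. Let $\CV^r(\bW)\subseteq\CV^r$ be the open set of graphs in which every $W_i$ is spanned by classes of edges, and set
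\[
\cN(\bW)\coloneqq H_c^{3n-4}(\CV^r(\bW);\Z).
\]
On the empty simplex, these systems take the values
\[
N\coloneqq\cO(\emptyset)=H_c^{3n-4}(\CV;\Z),\qquad
N^r\coloneqq\cO^r(\emptyset)=\cN(\emptyset)=H_c^{3n-4}(\CV^r;\Z).
\]
Reduced homology is formed using these values in degree $-1$.

\begin{theorem}
\label{thm:main}
For all $n\geq2$, there are isomorphisms of $\Out(F_n)$-modules
\[
D\;\cong\;\tilde H_{n-2}(\partial\FS;\cO)\;\cong\;\tilde H_{n-2}(\partial\FS^r;\cO^r)\;\cong\;\tilde H_{n-2}(T_n;\cN),
\]
and these three reduced homologies vanish in all other degrees. In particular, there is an exact sequence
\[
0\to D\to\bigoplus_{W_1\subset\dots\subset W_{n-1}}\cN(\bW)\to\dots\to\bigoplus_{W_1}\cN(\bW)\to N^r\to0 .
\]
\end{theorem}

The coefficients cannot be dropped, as $\tilde H_{n-2}(\partial\FS;\Z)=0$ by \cite[Theorem B]{BG}.

The argument of Borel--Serre uses that the symmetric space, and its intersection with a small neighbourhood of any boundary point, is homeomorphic to a Euclidean space. Our substitute is the following theorem.

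\begin{theorem}
\label{thm:infinity}
Let $n\geq 2$.
\begin{enumerate}
\item Both $\CV$ and $\CV^r$ are $(3n-6)$-connected at infinity.
\item Let $U$ be one of the spaces $\CV(\tau)$, $\CV^r(\tau)$ or $\CV^r(\bW)$, where $\tau$ and $\bW$ may be empty. Then $H^q_c(U;\Z)=0$ for $q\neq3n-4$, and $H_c^{3n-4}(U;\Z)$ is free abelian.
\end{enumerate}
\end{theorem}

The first part concerns Outer space itself, on which $G$ does not act cocompactly. It should be compared with the main result of \cite{BF}, which says that the cocompact models are $(2n-5)$-connected at infinity. We do not use that result. Virtual duality of $G$ comes out of our argument for the same reason as in \cite{BS}: the building has dimension $n-2$.

\subsection{Connection to Steinberg modules and graph complexes}

Theorem~\ref{thm:main} exhibits $D$ as a Steinberg module with coefficients. This gives an analogue of the Ash--Rudolph theorem \cite{AR} and a direct comparison between the cohomology of $\Out(F_n)$ and that of $\SL_n(\Z)$. Let $G^+\leq G$ be the preimage of $\SL_n(\Z)$, and let $A_n=(N^r\otimes\Q)_{G^+}$. This is a finite-dimensional space of trivalent graphs modulo IHX relations, and it is non-zero for all $n\geq2$.

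\begin{corollary}
\label{cor:steinberg}
The module $D$ is generated by the integral apartment classes \eqref{eq:apartment}, which are indexed by marked trivalent graphs with a spanning tree. There is a $G^+$-equivariant surjection $D\otimes\Q\to\St\otimes A_n$. If $\Lambda\leq G^+$ has finite index, $\bar\Lambda$ is its image in $\SL_n(\Z)$ and $L$ is a $\Q\bar\Lambda$-module, then this induces a surjection
\[
H^{2n-3}(\Lambda;L)\to H^{\binom n2}(\bar\Lambda;L)\otimes A_n .
\]
\end{corollary}

The second application concerns Kontsevich's commutative graph complex. By Conant--Vogtmann \cite{CoV}, its homology in rank $n$ is $H^G_\bullet(\FS,\partial\FS;\Bbbk)$, with $\Bbbk=\Q$ in the even case and $\Bbbk=\Q^{\det}$ in the odd case; see also \cite[Section 9.2]{Br}. If Outer space were a manifold, this would be group cohomology with coefficients twisted by an orientation character. The correct statement replaces that character by $N$.

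\begin{corollary}
\label{cor:lefschetz}
Let $\Lambda\leq G$ have finite index. Let $R=\Q$, or let $R=\Z$ and assume that $\Lambda$ is torsion-free. For every $R\Lambda$-module $L$ and all $q$, we have
\[
H_q^\Lambda(\FS,\partial\FS;L)\cong\Ext_{R\Lambda}^{3n-4-q}(N\otimes R,L).
\]
In particular, commutative graph homology $j$ degrees below the trivalent one is dual to $H_j(\Out(F_n);N\otimes\Bbbk)$.
\end{corollary}

Thus marked trivalent graphs modulo IHX determine both versions of commutative graph homology in every degree. In Corollary~\ref{cor:bonds}, we combine this with the bond thickenings of \cite{Br} to compute the compactly supported cohomology of the locus of $3$-vertex connected graphs.

\subsection{Structure of the proof}

\paragraph{The local step}
The ways of blowing up a vertex of a graph form a complex of trees, which is spherical by a result of Vogtmann \cite{Vo90}. In Section~\ref{sec:trees}, we show that it stays spherical if one only allows edges whose weight passes certain thresholds. We decompose a tree along the path between two leaves. This reduces the problem to removing a convex set from a sphere, where convexity comes from a theorem of Lov\'asz on submodular functions \cite{Lo}.

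\paragraph{The filtration}
In Section~\ref{sec:filtration}, we sort graphs by the smallest rose to which they collapse, and we deduce Theorem~\ref{thm:infinity}. Ordering roses by a norm and expressing norms as cuts in a Whitehead graph are ideas of Culler--Vogtmann \cite{CV}. The use of norm-increasing blow-ups to study the topology at infinity is due to Bestvina--Feighn \cite{BF}, and related sphericity results are proved there and in \cite{BSV}. The additional feature of our local step is that the thresholds can be ranked in any order. This lets us adapt the filtration to a flag $\bW$.

\paragraph{Passing to the boundary}
In Section~\ref{sec:finish}, a double complex takes the place of Poincar\'e--Lefschetz duality and gives Theorem~\ref{thm:main}. The corollaries are proved in Section~\ref{sec:applications}.

\subsection{Outlook}

This article does not address the homotopy type of $\partial\FS$, which is the subject of \cite{Br}. It does raise questions about the modules $N$ and $N^r$. Firstly, Section~\ref{sec:applications} provides a natural map $D\to\St\otimes N^r$, and we do not know whether it is injective. Secondly, the proof of Theorem~\ref{thm:infinity} gives a filtration of $N$ with explicit quotients, but it is not $G$-invariant. By Corollary~\ref{cor:lefschetz}, an invariant replacement would give information about graph homology near its top degree.

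\section{Definitions}

\subsection{(Poset) topology}

We identify a poset with its order complex. A simplicial complex is \emph{$d$-spherical} if it has dimension at most $d$ and is $(d-1)$-connected. For $d\geq0$, such a complex is a wedge of $d$-spheres up to homotopy, and it may be contractible. For $d=-1$, it is empty. The join of a $d$-spherical and a $d'$-spherical complex is $(d+d'+1)$-spherical.

A space $X$ is \emph{$d$-connected at infinity} if every compact set $C$ lies in a compact set $C^+$ such that all maps $S^i\to X\setminus C^+$ with $i\leq d$ are null-homotopic in $X\setminus C$.

A \emph{coefficient system} $\mathcal F$ on a simplicial complex $\Delta$ consists of an abelian group $\mathcal F(s)$ for every simplex $s$, including the empty one, and compatible maps $\mathcal F(s)\to\mathcal F(s')$ for $s'\subseteq s$. We write $\tilde H_\bullet(\Delta;\mathcal F)$ for the homology of the oriented chain complex that has $\bigoplus_{\dim s=p}\mathcal F(s)$ in degree $p\geq-1$.

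\subsection{Complexes of sphere systems}
\label{sec:spheres}

We use Hatcher's model of Outer space \cite{Ha}. Let $M$ be the connected sum of $n$ copies of $S^1\times S^2$. The vertices of $\FS$ are the isotopy classes of essential $2$-spheres in $M$. Its simplices, the \emph{sphere systems}, are the sets of classes with disjoint representatives. The full subcomplex on the non-separating spheres is $\FS^r$. Throughout, $\cS$ denotes either $\FS$ or $\FS^r$.

The \emph{dual graph} $\Gamma(\sigma)$ of a system $\sigma$ has a vertex for each complementary region and an edge for each sphere. We identify spheres with their edges, so that removing a sphere collapses an edge. We say that $\sigma$ \emph{fills} if all complementary regions are simply connected. Filling systems correspond to marked graphs of rank $n$ in which every vertex has valence at least three. They have between $n$ and $3n-3$ spheres; the two extremes are the roses and the trivalent graphs. The systems in $\cS$ that do not fill form the subcomplex $\partial\cS$, and the open simplices of the filling ones make up $\CV$ or $\CV^r$.

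\subsubsection*{Cohomology classes}

Let $V=H^1(M;\Q)=H^1(F_n;\Q)$. A co-oriented sphere $S$ has a Poincar\'e dual class $\xi_S\in V$, which is zero exactly if $S$ separates. Write $\langle\sigma\rangle\subseteq V$ for the span of the classes of the spheres in $\sigma$. This is the image of the injective map $H^1(\Gamma(\sigma);\Q)\to V$, so its dimension is the rank of $\Gamma(\sigma)$. In particular, $\sigma$ fills if and only if $\langle\sigma\rangle=V$.

\subsubsection*{Links}

A \emph{split} of a finite set $H$ is a partition into two \emph{sides}, each with at least two elements. Two splits are \emph{compatible} if a side of one is contained in a side of the other.

Let $\rho$ be a filling system. For a vertex $v$ of $\Gamma(\rho)$, let $H_v$ be the set of half-edges at $v$. The link of $\rho$ in $\FS$ is the join, over all $v$, of the complexes of pairwise compatible splits of $H_v$. In particular, it is finite. If the sphere $S$ corresponds to a split with side $A\subset H_v$, then
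\begin{equation}
\label{eq:class}
\xi_S=\pm\sum_{h\in A}\xi_h ,
\end{equation}
where $\xi_h$ is the class of the edge containing $h$, co-oriented away from $v$ along $h$. The two halves of a loop contribute opposite classes. The sphere $S$ is non-separating if and only if some component of $\Gamma(\rho)\setminus\{v\}$ contains half-edges from both $A$ and $H_v\setminus A$.

\subsubsection*{The spine}

The \emph{spine} $K$ is the poset of filling systems in $\cS$. It is a cube complex with one cube $[0,1]^{\sigma\setminus\tau}$ for each pair $\tau\subseteq\sigma$ of filling systems \cite{HV2}, and it has dimension $2n-3$. By \cite{CV}, both versions of Outer space and of the spine are contractible, and $G$ acts on $K$ properly and cocompactly. Hence, there are isomorphisms of $G$-modules
\begin{equation}
\label{eq:spine}
H^k(G;\Z G)\cong H_c^k(K;\Z),
\end{equation}
see \cite[Section VIII.7]{Bro}.

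\subsection{The orientation systems}

Let $Y\subseteq\cS$ be an upwards-closed set of filling systems. Let $C^\bullet(Y)$ be the complex of finitely supported simplicial cochains of $\cS$ that vanish outside $Y$. It is generated by the duals $\sigma^*$ of the oriented simplices $\sigma\in Y$. Its differential is
\[
\delta[S_0,\dots,S_q]^*=\sum_S[S,S_0,\dots,S_q]^*,
\]
where $S$ runs through the finitely many vertices of the link in $\cS$. We denote its cohomology by $H^\bullet(Y)$. The open simplices of $Y$ form an open subset of $\CV$ or $\CV^r$. Filtering this subset by dimension shows that $H^\bullet(Y)$ is its compactly supported cohomology.

The group $H^{3n-4}(Y)$ is generated by the trivalent graphs in $Y$. There is one relation for each graph in $Y$ with $3n-4$ edges. Such a graph has a unique vertex of valence four, and the relation says that the three blow-ups of this vertex add up to zero. This is the IHX relation. In the reduced case, a term is omitted if it has a separating edge.

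\begin{definition}
Let $\tau$ be a possibly empty system in $\cS$. Let $\bW$ be a possibly empty chain of subspaces $W_1\subset\dots\subset W_k$ of $V$ that contain $\langle\tau\rangle$. We define $Y(\tau,\bW)$ as the set of filling systems $\sigma\in\cS$ such that $\tau\subseteq\sigma$ and every $W_i$ is spanned by classes of spheres in $\sigma$.
\end{definition}

These sets are upwards closed. The group $H^{3n-4}(Y(\tau,\emptyset))$ is $\cO(\tau)$ if $\cS=\FS$ and $\cO^r(\tau)$ if $\cS=\FS^r$. For $\cS=\FS^r$, we also have $\cN(\bW)=H^{3n-4}(Y(\emptyset,\bW))$. Passing to a face of $\tau$ or of $\bW$ enlarges the set $Y$. The resulting inclusions of cochain complexes make $\cO$, $\cO^r$ and $\cN$ into $G$-equivariant coefficient systems.

\section{Trees with admissible edges}
\label{sec:trees}

A real function $\phi$ on the subsets of a finite set is \emph{submodular} if
\[
\phi(I)+\phi(J)\geq\phi(I\cap J)+\phi(I\cup J)
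\]
for all $I$ and $J$. We write $[m]=\{1,\dots,m\}$.

\subsection{A convexity lemma}

\begin{lemma}
\label{lem:convex}
Let $m\geq1$ and let $\phi$ be a submodular function on the subsets of $[m]$ with $\phi(\emptyset)\geq0$ and $\phi([m])\geq0$. Then the poset
\[
P=\{\emptyset\neq I\subsetneq[m]\mid\phi(I)\geq0\}
\]
is $(m-2)$-spherical.
\end{lemma}

\begin{proof}
If $P$ contains all proper non-empty subsets, then it is an $(m-2)$-sphere. We assume that this is not the case and show that $P$ is contractible.

We may lower $\phi(\emptyset)$ and $\phi([m])$ to $0$. Indeed, the submodular inequality is an identity for nested $I$ and $J$, and for all other pairs these two values can only occur on its right-hand side.

Let $E=\R^m/\R(1,\dots,1)$ and let $1_I\in E$ be the image of the indicator vector of $I$. The space $E$ is divided into simplicial cones, one for each chain of proper non-empty subsets $I$, spanned by the corresponding vectors $1_I$. Let $\hat\phi\colon E\to\R$ be the function that is linear on each cone and satisfies $\hat\phi(1_I)=\phi(I)$. Lov\'asz \cite{Lo} showed that this piecewise linear extension of a submodular function is convex. So $\Omega=\{\hat\phi<0\}$ is a convex cone that does not contain $0$. By assumption, it contains some point $p$.

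The set $X=E\setminus(\Omega\cup\{0\})$ is star-shaped about $-p$. To see this, note first that $-p\in X$. If $x\in X$ and the point $(1-t)x-tp$ were in $\Omega\cup\{0\}$ for some $0<t<1$, then adding $tp$ would give $x\in\Omega$, a contradiction. Hence, $X$ is contractible.

Write $x\in X$ as $\sum a_I1_I$, where $I$ runs through a chain and all $a_I$ are positive. As $\hat\phi(x)\geq0$, at least one of these $I$ lies in $P$. Shrinking the coefficients $a_I$ with $I\notin P$ linearly to zero therefore avoids the origin, and it does not decrease $\hat\phi$. This is a deformation retraction of $X$ onto a copy of $P\times(0,\infty)$.
\end{proof}

\subsection{The complex of admissible splits}

Let $H$ be a finite set with $|H|\geq3$. Let $w$ be a submodular function on its subsets such that $w(A)=w(H\setminus A)$. Suppose that we are given an ordered list of pairs $\{x_1,y_1\},\dots,\{x_l,y_l\}$ of distinct elements of $H$, together with real numbers $c_1,\dots,c_l$, which we call \emph{thresholds}. The pairs may overlap or repeat, and the thresholds need not be monotone. A subset of $H$ \emph{separates} a pair if it contains exactly one of its two elements.

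\begin{definition}
\label{def:admissible}
A subset $A\subset H$ is \emph{admissible} if it separates some pair on the list and $w(A)\geq c_i$, where $\{x_i,y_i\}$ is the first pair that it separates. A split is admissible if its sides are. Let $Z(H)$ be the complex whose simplices are the sets of pairwise compatible admissible splits.
\end{definition}

\begin{proposition}
\label{prop:trees}
If all one-element subsets of $H$ are admissible, then $Z(H)$ is $(|H|-4)$-spherical.
\end{proposition}

\begin{proof}
We use induction on $|H|$. For $|H|=3$, the complex is empty, so let $|H|\geq4$. The list is not empty; write $x=x_1$, $y=y_1$ and $H'=H\setminus\{x,y\}$.

A simplex $T$ of $Z(H)$ determines a partition $\cB(T)$ of $H'$. Its blocks are the maximal sides of splits in $T$ that are contained in $H'$, together with the remaining singletons. If we view $T$ as a tree with leaves $H$, then the blocks are the leaf sets of the branches attached to the path from $x$ to $y$. All blocks are admissible.

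Fix a partition $\cB=\{B_1,\dots,B_m\}$ of $H'$ into admissible blocks. Let $s_\cB$ be the simplex formed by the splits with a side $B_i$, where $|B_i|\geq2$. A simplex $T$ with $\cB(T)=\cB$ consists of $s_\cB$ and of splits of the following two kinds.

\emph{Splits that separate $x$ from $y$.} Such a split has a side $\{x\}\cup\bigcup_{i\in I}B_i$, where $\emptyset\neq I\subsetneq[m]$. It separates the first pair on the list, so it is admissible if and only if
\[
\phi(I)\coloneqq w\Big(\{x\}\cup\bigcup_{i\in I}B_i\Big)-c_1\geq0 .
\]
Two such splits are compatible if and only if their index sets are nested. The function $\phi$ is submodular. As $\{x\}$ and $\{y\}$ are admissible, we have $\phi(\emptyset)\geq0$ and $\phi([m])=w(\{y\})-c_1\geq0$. By Lemma~\ref{lem:convex}, the admissible splits of this kind form an $(m-2)$-spherical complex $P_\cB$.

\emph{Splits with a side properly contained in some $B_i$.} Let $H_i$ be the quotient of $H$ in which $H\setminus B_i$ is identified to one element. The splits in question are the splits of $H_i$. Define $w$ on subsets of $H_i$ by taking preimages. Map the list of pairs to $H_i$ and discard the pairs whose elements become equal. Then a subset of $H_i$ is admissible if and only if its preimage is. In particular, all singletons of $H_i$ are admissible, because $B_i$ is. As $3\leq|H_i|=|B_i|+1<|H|$, the complex $Z(H_i)$ is $(|B_i|-3)$-spherical by induction.

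Splits from different ones of these complexes are always compatible. So the simplices with $\cB(T)=\cB$ are exactly the unions of $s_\cB$ with a possibly empty simplex of the join $J_\cB$ of $P_\cB$ and all $Z(H_i)$ with $|B_i|\geq2$. We have
\begin{equation}
\label{eq:count}
|s_\cB|+(m-1)+\sum_{|B_i|\geq2}(|B_i|-2)=m-1+\sum_{i=1}^m(|B_i|-1)=|H|-3 .
\end{equation}

Removing a split from $T$ leaves $\cB(T)$ unchanged, unless the split belongs to $s_{\cB(T)}$, in which case the number of blocks increases. Hence, the simplices with at least $m$ blocks form a subcomplex $Z_m$, and we get a filtration
\[
Z_{|H|-2}\subseteq\dots\subseteq Z_2\subseteq Z_1=Z(H).
\]
Its first term is $P_\cB$ for the partition into singletons, so it is $(|H|-4)$-spherical. For $m<|H|-2$, the complex $Z_m$ is obtained from $Z_{m+1}$ by attaching $s_\cB*J_\cB$ along $\partial s_\cB*J_\cB$ for each $\cB$ with $m$ blocks. Here $s_\cB$ is non-empty, so $s_\cB*J_\cB$ is contractible. By \eqref{eq:count}, it has dimension at most $|H|-4$, and $\partial s_\cB*J_\cB$ is $(|H|-5)$-spherical. Up to homotopy, each step therefore attaches only cells of dimension $|H|-4$, and every $Z_m$ is $(|H|-4)$-spherical.
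\end{proof}

\section{A filtration of Outer space and its links}
\label{sec:filtration}

In this section, we prove Theorem~\ref{thm:infinity}.

\subsection{A norm on spheres}

We use a real-valued form of the Culler--Vogtmann norm.

\begin{lemma}
\label{lem:norm}
One can assign a number $\|S\|\geq0$ to every vertex $S$ of $\FS$ such that the following hold.
\begin{enumerate}
\item Distinct spheres in a common system have distinct norms.
\item For every $t$, only finitely many filling systems $\sigma$ satisfy $\|\sigma\|\coloneqq\sum_{S\in\sigma}\|S\|\leq t$.
\item Let $\rho$ be a filling system and $v$ a vertex of $\Gamma(\rho)$. There is a submodular function $w_v$ on the subsets of $H_v$, invariant under taking complements, such that $w_v(A)$ is the norm of the corresponding sphere whenever $A$ is a single half-edge or a side of a split.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a basis $a_1,\dots,a_n$ of $F_n$ and enumerate the non-trivial conjugacy classes as $\gamma_1,\gamma_2,\dots$. Let $\ell_S(\gamma)$ be the translation length of $\gamma$ on the Bass--Serre tree of $S$. For any filling system $\sigma\ni S$, this is the number of times that the cyclically reduced loop representing $\gamma$ in $\Gamma(\sigma)$ crosses the edge $S$. For fixed $S$, it is at most a constant multiple of the word length $|\gamma|$. Choose numbers $\lambda_j\in(0,2^{-j}/|\gamma_j|)$ independently and uniformly at random, and set
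\[
\|S\|=\sum_j\lambda_j\ell_S(\gamma_j)<\infty .
\]

For the first property, let $S\neq S'$ lie in a common system, which we may enlarge to a filling one. If the edge $S'$ is a loop, then this loop crosses $S'$ but not $S$. Otherwise, deleting $S'$ leaves a graph with all valences at least two. In this graph, $S$ lies on a cyclically reduced loop, which crosses $S$ but not $S'$. In both cases $\ell_S\neq\ell_{S'}$, so $\|S\|=\|S'\|$ has probability zero. There are only countably many pairs, so we can fix the $\lambda_j$ such that the first property holds.

Every filling system contains a rose, and every rose lies in finitely many systems. So it suffices to prove the second property for roses. In a rose of norm at most $t$, all $a_i$ and $a_ia_j$ have translation length at most some integer $b$ that depends only on $t$. In the universal cover, the axes of $a_i$ and $a_j$ are then at distance at most $b/2$. The $b$-neighbourhoods of the axes are pairwise intersecting subtrees, so they have a common vertex. Every $a_i$ moves this vertex by at most $3b$. Hence, the marking can be represented by $n$ edge loops of length at most $3b$, which leaves finitely many possibilities.

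For the third property, let $h\neq h'$ be in $H_v$. Let $u(h,h')\geq0$ be the number of times that the cyclically reduced loops $\gamma_j$ in $\Gamma(\rho)$ take the turn $\{h,h'\}$, counted with the weights $\lambda_j$. Set
\[
w_v(A)=\sum_{h\in A,\ h'\notin A}u(h,h').
\]
This is the cut function of a graph with non-negative weights, so it is submodular and invariant under complements. After blowing up the split with side $A$, a reduced loop crosses the new edge once for each turn between $A$ and its complement. The same count applies to a single half-edge.
\end{proof}

\subsection{The smallest base of a system}

Fix $\cS$, $\tau$ and $\bW=(W_1\subset\dots\subset W_k)$, and write $Y=Y(\tau,\bW)$. Set $W_0=\langle\tau\rangle$ and $W_{k+1}=V$. The \emph{level} of a sphere $S$ is the least $i\geq0$ with $\xi_S\in W_i$.

\begin{definition}
A \emph{base} is a system $\rho=\tau\sqcup\beta_1\sqcup\dots\sqcup\beta_{k+1}$ in $\cS$, where $\beta_i$ consists of spheres of level $i$ whose classes form a basis of $W_i/W_{i-1}$.
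\end{definition}

If $\tau$ and $\bW$ are empty, then the bases are the roses. In general, a system in $\cS$ lies in $Y$ if and only if it contains a base.

We recall the exchange property of weighted bases. In a finite spanning family of vectors with distinct weights, there is a unique basis of least total weight. It is the only basis whose weight cannot be decreased by exchanging one vector. We apply this in each $W_i/W_{i-1}$ to the spheres of level $i$ in a system $\sigma\in Y$. It follows that $\sigma$ contains a unique base $\rho(\sigma)$ of least norm, and that this is the only base in $\sigma$ whose norm cannot be decreased by exchanging one sphere.

For a base $\rho$, call a vertex $S$ of its link in $\cS$ \emph{reducing} if replacing one sphere of $\rho\setminus\tau$ by $S$ gives a base of smaller norm. Let $Z(\rho)$ be the full subcomplex of the link on the vertices that are not reducing. The previous paragraph shows that
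\begin{equation}
\label{eq:stratum}
\{\sigma\in Y\mid\rho(\sigma)=\rho\}=\{\rho\cup T\mid T\text{ is a possibly empty simplex of }Z(\rho)\}.
\end{equation}

\begin{lemma}
\label{lem:link}
For every base $\rho$, the complex $Z(\rho)$ is $(3n-4-|\rho|)$-spherical.
\end{lemma}

\begin{proof}
Let $\beta=\rho\setminus\tau$. The class of a sphere $e\in\beta$ is not in the span of the other classes of $\rho$. So collapsing $e$ lowers the rank of $\Gamma(\rho)$, which means that $e$ is a loop.

Let $v$ be a vertex of $\Gamma(\rho)$ and let $S$ correspond to a split of $H_v$ with side $A$. By \eqref{eq:class}, we have
\[
\xi_S\equiv\sum_e\pm\xi_e\pmod{W_0},
\]
where $e$ runs through the loops of $\beta$ at $v$ whose two halves are separated by $A$. If there are no such loops, then $S$ has level $0$ and is not reducing. Otherwise, the level of $S$ is the highest level $i$ among these loops. Replacing a sphere of $\beta$ by $S$ then gives a base exactly if this sphere is one of the separated loops of level $i$. So $S$ is reducing if and only if $\|S\|$ is smaller than the largest norm of such a loop.

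We express this in terms of Definition~\ref{def:admissible}, using the function $w_v$ and the following list of pairs in $H_v$. It starts with the loops $e\in\beta$ at $v$, each regarded as the pair of its halves and given the threshold $\|e\|$. They are sorted by decreasing level and, within a level, by decreasing norm. They are followed by pairs with threshold $0$. For $\cS=\FS$, these are all pairs in $H_v$. For $\cS=\FS^r$, they are the pairs of half-edges that lie in a common component of $\Gamma(\rho)\setminus\{v\}$.

A split separates some pair on this list if and only if its sphere lies in $\cS$. By the discussion above, it is admissible if and only if this sphere is moreover not reducing. Hence, $Z(\rho)$ is the join of the complexes $Z(H_v)$.

We check that singletons $\{h\}$ are admissible. If $h$ is a half of $e\in\beta$, then the first pair that it separates is $e$, and $w_v(\{h\})=\|e\|$. If $h$ is a half of an edge in $\tau$, then it only separates pairs with threshold $0$. It separates at least one of them; for $\cS=\FS^r$, this holds because the edge is non-separating.

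By Proposition~\ref{prop:trees}, each $Z(H_v)$ is $(|H_v|-4)$-spherical. The graph $\Gamma(\rho)$ has $|\rho|-n+1$ vertices, so $\sum_v(|H_v|-3)=3n-3-|\rho|$, and the claim follows.
\end{proof}

By Lemma~\ref{lem:norm}, we can list the bases as $\rho_1,\rho_2,\dots$ in order of non-decreasing norm.

\subsection{Cohomology with compact supports}

The second part of Theorem~\ref{thm:infinity} is a special case of the following.

\begin{proposition}
\label{prop:top}
The cohomology $H^q(Y(\tau,\bW))$ vanishes for $q\neq3n-4$ and is free abelian for $q=3n-4$.
\end{proposition}

\begin{proof}
Let $Y_j$ be the set of systems in $\cS$ that contain one of $\rho_1,\dots,\rho_j$, so that $Y_0=\emptyset$. These sets are upwards closed, and $C^\bullet(Y)$ is the increasing union of the subcomplexes $C^\bullet(Y_j)$. Since the base of least norm in a system is unique, $Y_j\setminus Y_{j-1}$ is the set of all $\sigma$ with $\rho(\sigma)=\rho_j$. By \eqref{eq:stratum}, the quotient $C^\bullet(Y_j)/C^\bullet(Y_{j-1})$ is the augmented cochain complex of $Z(\rho_j)$, shifted up by $|\rho_j|$. By Lemma~\ref{lem:link}, its cohomology is free abelian and concentrated in degree $3n-4$.

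By induction, the same holds for every $C^\bullet(Y_j)$, and the maps $H^{3n-4}(Y_{j-1})\to H^{3n-4}(Y_j)$ are injective with free cokernel. The claim follows by passing to the colimit.
\end{proof}

\subsection{Connectivity at infinity}

\begin{proof}[Proof of the first part of Theorem~\ref{thm:infinity}]
Let $X=\cS\setminus\partial\cS$. Take $\tau$ and $\bW$ to be empty, so that $\rho_1,\rho_2,\dots$ are the roses. We describe a point $x\in X$ by weights $x_S\geq0$ whose support is a filling system, normalised so that the \emph{largest} weight is $1$. Let $f_i(x)=\min_{S\in\rho_i}x_S$. For $\varepsilon>0$, the set $\{f_i\geq\varepsilon\}$ is a compact subset of $X$, as it is closed in the finite closed star of $\rho_i$. The open sets $\{f_i>\varepsilon\}$, for all $i$ and $\varepsilon>0$, cover $X$.

Let $C\subset X$ be compact. Choose $j$ and $0<\varepsilon_1<\dots<\varepsilon_j<1$ such that the sets $\{f_i>\varepsilon_i\}$ with $i\leq j$ cover $C$. Consider the closed subpolyhedra
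\[
X_i=\{x\in X\mid f_l(x)\leq\varepsilon_l\text{ for all }l\leq i\},\qquad X=X_0\supseteq X_1\supseteq\dots\supseteq X_j .
\]
The set $X_j$ avoids $C$ and contains the complement of a compact set. So it suffices to show that $X_j$ is $(3n-6)$-connected.

The space $X_{i-1}$ is obtained from $X_i$ by attaching $Q=X_{i-1}\cap\{f_i\geq\varepsilon_i\}$ along $Q_0=X_{i-1}\cap\{f_i=\varepsilon_i\}$. Let $x\in Q$ and let $S$ be reducing for $\rho_i$. Exchanging $S$ for a suitable sphere of $\rho_i$ gives a rose $\rho_l$ with $l<i$. We have $f_l(x)\leq\varepsilon_l<\varepsilon_i$, while all spheres of $\rho_i$ have weight at least $\varepsilon_i$. Hence, $x_S\leq\varepsilon_l<1$. Shrinking the weights of all reducing spheres linearly to zero therefore preserves the normalisation. It does not change $f_i$ and does not increase any $f_l$. So it is a deformation retraction of the pair $(Q,Q_0)$ onto its part in $\rho_i*Z(\rho_i)$.

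By \eqref{eq:stratum}, the functions $f_l$ with $l<i$ vanish on $\rho_i*Z(\rho_i)$, so the only remaining condition there is $f_i\geq\varepsilon_i$. Replacing $x_S$ by $(x_S-\varepsilon_i)/(1-\varepsilon_i)$ for $S\in\rho_i$, we obtain
\[
(Q,Q_0)\simeq\big(\rho_i*Z(\rho_i),\ \partial\rho_i*Z(\rho_i)\big).
\]
The first complex is contractible, and the second is $(3n-5)$-spherical by Lemma~\ref{lem:link}. Up to homotopy, $X$ is therefore obtained from $X_j$ by attaching cells of dimension $3n-4$. As $X$ is contractible, $X_j$ is $(3n-6)$-connected.
\end{proof}

\section{Finishing the proof of the main theorem}
\label{sec:finish}

\subsection{A double complex}

Let $\Delta$ be a simplicial complex with a $G$-action. Suppose that every filling system $\sigma\in\cS$ is assigned a subcomplex $\Delta(\sigma)$, equivariantly and such that $\sigma\subseteq\sigma'$ implies $\Delta(\sigma)\subseteq\Delta(\sigma')$. For a possibly empty simplex $s$ of $\Delta$, the set $Y_s=\{\sigma\mid s\in\Delta(\sigma)\}$ is upwards closed. Consider
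\[
B(\Delta)\coloneqq\bigoplus_{\sigma}\tilde C_\bullet(\Delta(\sigma))\otimes\Z\sigma^*=\bigoplus_s\Z s\otimes C^\bullet(Y_s),
\]
where $\tilde C_\bullet$ denotes augmented simplicial chains. The boundary $\partial$ of the first factor commutes with the coboundary $\delta$ of the second. We give $s\otimes\sigma^*$ the degree $k=\dim\sigma-\dim s$ and use the total differential $d=\delta-(-1)^k\partial$. Both dimensions are bounded, so the two spectral sequences of this double complex give the following.

\begin{enumerate}
\item[(a)] If every $H^\bullet(Y_s)$ is concentrated in degree $3n-4$, then
\[
H^k(B(\Delta))\cong\tilde H_{3n-4-k}\big(\Delta;\,s\mapsto H^{3n-4}(Y_s)\big).
\]
\item[(b)] A chain map $\tilde C_\bullet(\Delta)\to\tilde C_\bullet(\Delta')$ that restricts to quasi-isomorphisms $\tilde C_\bullet(\Delta(\sigma))\to\tilde C_\bullet(\Delta'(\sigma))$ for all $\sigma$ induces a quasi-isomorphism $B(\Delta)\to B(\Delta')$. If all $\Delta(\sigma)$ are contractible, then $B(\Delta)$ is acyclic.
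\end{enumerate}

\subsection{The simplicial boundary}

For $\Delta=\cS$, let $\Delta(\sigma)$ be the closed simplex $\sigma$. For $\Delta=\partial\cS$, let $\Delta(\sigma)=\sigma\cap\partial\cS$ be the complex of its non-filling faces.

\begin{lemma}
\label{lem:boundary}
For all $k$, there is an isomorphism of $G$-modules $H^k(G;\Z G)\cong H^{k+1}(B(\partial\cS))$.
\end{lemma}

\begin{proof}
The complex $B(\cS)$ is acyclic by (b). By \eqref{eq:spine}, it therefore suffices to identify $B(\cS)/B(\partial\cS)$ with the compactly supported cellular cochain complex of the spine.

This quotient has one generator for each pair $\tau\subseteq\sigma$ of filling systems, that is, for each cube of $K$. If $\sigma\setminus\tau=\{S_1,\dots,S_k\}$, we write this generator as
\[
(\tau\mid S_1,\dots,S_k)=[\tau]\otimes[S_1,\dots,S_k,\tau]^*.
\]
It has degree $k$, is alternating in the $S_i$ and does not depend on the ordering of $\tau$. The differential is
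\[
d(\tau\mid S_1,\dots,S_k)=\sum_{S\notin\sigma}(\tau\mid S,S_1,\dots,S_k)-\sum_{S\in\tau}(\tau\setminus\{S\}\mid S,S_1,\dots,S_k).
\]
The first sum is over those $S$ with $\sigma\cup\{S\}\in\cS$, and the second is over those $S$ for which $\tau\setminus\{S\}$ fills. These sums list the cubes in which the given cube is the face where the coordinate of $S$ equals $0$ and $1$, respectively. So $d$ is the cubical coboundary, up to an overall sign. The identification is $G$-equivariant.
\end{proof}

For a simplex $\tau$ of $\partial\cS$, we have $Y_\tau=Y(\tau,\emptyset)$. So Proposition~\ref{prop:top}, (a) and Lemma~\ref{lem:boundary} give
\begin{equation}
\label{eq:boundary}
H^k(G;\Z G)\cong\tilde H_{3n-5-k}(\partial\FS;\cO)\cong\tilde H_{3n-5-k}(\partial\FS^r;\cO^r)
\end{equation}
for all $k$.

\subsection{The building}

Now let $\cS=\FS^r$. For a filling system $\sigma$, let $T_n(\sigma)\subseteq T_n$ be the poset of proper non-zero subspaces of $V$ that are spanned by classes of spheres in $\sigma$. For a flag $\bW$, we then have $Y_\bW=Y(\emptyset,\bW)$.

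\begin{lemma}
\label{lem:building}
There is a $G$-equivariant quasi-isomorphism $B(\partial\FS^r)\to B(T_n)$.
\end{lemma}

\begin{proof}
Non-separating spheres have non-zero classes, and non-filling systems do not span $V$. So $\tau\mapsto\langle\tau\rangle$ is an equivariant poset map from the poset of non-empty simplices of $\partial\FS^r$ to $T_n$. It maps $\sigma\cap\partial\FS^r$ to $T_n(\sigma)$. For $W\in T_n(\sigma)$, the poset of non-empty $\tau\subseteq\sigma$ with $\langle\tau\rangle\subseteq W$ has the greatest element $\{S\in\sigma\mid\xi_S\in W\}$. By Quillen's fibre theorem \cite[Proposition 1.6]{Qu}, the map $\sigma\cap\partial\FS^r\to T_n(\sigma)$ is therefore a homotopy equivalence. We precompose with barycentric subdivision of chains and apply (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Lemmas~\ref{lem:boundary} and~\ref{lem:building}, together with Proposition~\ref{prop:top} and (a), give
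\[
H^k(G;\Z G)\cong\tilde H_{3n-5-k}(T_n;\cN)
\]
for all $k$. The right-hand side vanishes for $k<2n-3$ because $T_n$ has dimension $n-2$. The left-hand side vanishes for $k>2n-3$ because $K$ has dimension $2n-3$. So both sides are concentrated at $k=2n-3$, where $3n-5-k=n-2$. The statements about the two boundaries follow from \eqref{eq:boundary}.
\end{proof}

The proof shows that $H^\bullet(G;\Z G)$ is concentrated in one degree. It also shows that $D$ embeds in $\bigoplus_\bW\cN(\bW)$, which is free abelian by Proposition~\ref{prop:top}. By the Bieri--Eckmann criterion \cite[Theorem VIII.10.1]{Bro}, this recovers the theorem of Bestvina--Feighn that $G$ is a virtual duality group.

\section{Steinberg modules and graph complexes}
\label{sec:applications}

\subsection{Apartment classes}

Let $\sigma\in\FS^r$ be an oriented system of $3n-3$ spheres and let $\{S_1,\dots,S_n\}\subseteq\sigma$ be a rose. In other words, $\Gamma(\sigma)$ is a marked trivalent graph without separating edges, and the $S_i$ are the edges outside a spanning tree. Their classes form a basis of $H^1(F_n;\Z)$. For a permutation $\pi$ of $[n]$, let $\bW_\pi$ be the complete flag whose $i$-th subspace is spanned by the classes of $S_{\pi(1)},\dots,S_{\pi(i)}$. Then $\sigma$ defines an element $[\sigma]\in\cN(\bW_\pi)$ for every $\pi$. We call the cycle
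\begin{equation}
\label{eq:apartment}
\sum_\pi\operatorname{sgn}(\pi)\,\bW_\pi\otimes[\sigma]\ \in\ \tilde H_{n-2}(T_n;\cN)\cong D
\end{equation}
an \emph{integral apartment class}.

\begin{proof}[Proof of Corollary~\ref{cor:steinberg}]
For every filling system $\sigma$, the poset $T_n(\sigma)$ is the proper part of a geometric lattice of rank $n$. Its reduced homology is concentrated in degree $n-2$ by Folkman \cite{Fo}. By Bj\"orner \cite{Bj}, this homology is generated by the cycles $\sum_\pi\operatorname{sgn}(\pi)\bW_\pi$ associated with the bases of the lattice, which here come from the roses in $\sigma$. It follows that the inclusion of the subcomplex
\[
\bigoplus_\sigma\tilde H_{n-2}(T_n(\sigma))\otimes\Z\sigma^*\ \subseteq\ B(T_n)
\]
is a quasi-isomorphism. Its part of degree $2n-2$ is the sum over the trivalent $\sigma$. Hence, $D\cong H^{2n-2}(B(T_n))$ is generated by the classes \eqref{eq:apartment}.

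The maps $\cN(\bW)\to\cN(\emptyset)=N^r$ form a morphism from $\cN$ to a constant coefficient system. We obtain $G^+$-equivariant maps
\[
D\to\St\otimes N^r\to\St\otimes A_n .
\]
They send \eqref{eq:apartment} to $a\otimes[\sigma]$, where $a\in\St$ is the usual apartment class of an integral basis. The group $G^+$ acts trivially on $A_n$ and transitively on the integral apartments. So for each $\sigma$, the image contains $a\otimes[\sigma]$ for every integral apartment class $a$. These classes generate $\St$ by Ash--Rudolph \cite{AR}, and the elements $[\sigma]$ span $A_n$. Thus $D\otimes\Q\to\St\otimes A_n$ is surjective.

Virtual duality gives $H^{2n-3}(\Lambda;L)\cong(D\otimes L)_\Lambda$ and, by \cite{BS}, $H^{\binom n2}(\bar\Lambda;L)\cong(\St\otimes L)_{\bar\Lambda}$. The last statement follows because taking coinvariants is right exact.
\end{proof}

To see that $A_n\neq0$, note that $G^+$ preserves an orientation of $V$. Given this, an orientation of the simplex $\sigma$ amounts to a choice of cyclic orders at the vertices of $\Gamma(\sigma)$, up to an even number of reversals. Our relation then becomes the usual IHX relation for Jacobi diagrams, see \cite{CoV}. The weight system of $\mathfrak{sl}_2$ vanishes on graphs with a separating edge, so it defines a linear form on $A_n$. Its value on a necklace of $n-1$ bigons is $\pm3c^{n-1}$, where $c\neq0$ is the eigenvalue of the Casimir element on the adjoint representation.

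\subsection{Relation to the commutative graph complex}

Write $C^\bullet$ for the complex $C^\bullet(Y)$, where $Y$ consists of all filling systems in $\FS$, and write $C_\bullet=C_\bullet(\FS,\partial\FS)$.

\begin{proof}[Proof of Corollary~\ref{cor:lefschetz}]
The group $\Lambda$ acts on the filling systems with finitely many orbits. The stabilisers are finite, and their orders are invertible in $R$. So every $C^q\otimes R$ is a finitely generated projective $R\Lambda$-module. By Proposition~\ref{prop:top}, the sequence
\[
0\to C^{n-1}\otimes R\to\dots\to C^{3n-4}\otimes R\to N\otimes R\to0
\]
is a projective resolution. The map
\[
C_q\otimes_\Lambda L\to\Hom_\Lambda(C^q,L),\qquad x\otimes z\mapsto\Big(f\mapsto\sum_{g\in\Lambda}f(gx)\,gz\Big),
\]
commutes with the differentials. On each orbit, it is the norm map from the coinvariants to the invariants of the stabiliser, so it is an isomorphism. The homology of the left-hand side is $H^\Lambda_q(\FS,\partial\FS;L)$, and that of the right-hand side is $\Ext^{3n-4-q}_{R\Lambda}(N\otimes R,L)$. For the last statement, take $\Lambda=G$ and $L=\Bbbk$, and use that $\Ext^j_{\Q G}(N\otimes\Q,\Bbbk)$ is dual to $H_j(G;N\otimes\Bbbk)$.
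\end{proof}

Finally, let $C'\subset\FS$ be the $2$-bond thickening of $\partial\FS$ defined by Br\"uck \cite{Br}. For $n\geq3$, its complement is the open subset of Outer space formed by the $3$-vertex connected graphs.

\begin{corollary}
\label{cor:bonds}
Let $n\geq4$ and let $\Theta$ be the set of marked $\theta$-graphs, i.e.~graphs with two vertices joined by $n+1$ edges. Then
\[
H_c^q(\FS\setminus C';\Z)\cong
\begin{cases}
N&\text{if }q=3n-4,\\
\bigoplus_\Theta\Z^{(n-1)!}&\text{if }q=2n-1,\\
0&\text{otherwise.}
\end{cases}
\]
In particular, $N$ has a presentation that only involves $3$-vertex connected graphs.
\end{corollary}

\begin{proof}
By \cite[Theorem 3.1 and Proposition 8.1]{Br}, the inclusion $\partial\FS\hookrightarrow C'$ has a filtration by $G$-invariant subposets in which all steps but one are homotopy equivalences. The remaining step adds the pairwise incomparable elements of $\Theta$, each along a wedge of $(n-1)!$ spheres of dimension $2n-3$. So $H_\bullet(C',\partial\FS)$ is concentrated in degree $2n-2$, where it is $\bigoplus_\Theta\Z^{(n-1)!}$.

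Let $\Lambda\leq G$ be torsion-free of finite index. Both this homology and the chain groups of $(C',\partial\FS)$ are finitely generated free $\Z\Lambda$-modules. Hence, the chain complex is homotopy equivalent to its homology. Applying $\Hom_\Lambda(-,\Z\Lambda)$ to it gives the quotient $C^\bullet/C^\bullet(\FS\setminus C')$. The cohomology of this quotient is therefore $\bigoplus_\Theta\Z^{(n-1)!}$, concentrated in degree $2n-2$. As $2n-1<3n-4$, the claim follows from Proposition~\ref{prop:top} and the long exact sequence.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AR} A.~Ash and L.~Rudolph. The modular symbol and continued fractions in higher dimensions. \emph{Invent. Math.} 55 (1979).

\bibitem{BF} M.~Bestvina and M.~Feighn. The topology at infinity of $\Out(F_n)$. \emph{Invent. Math.} 140 (2000).

\bibitem{Bj} A.~Bj\"orner. On the homology of geometric lattices. \emph{Algebra Universalis} 14 (1982).

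\bibitem{BS} A.~Borel and J.-P.~Serre. Corners and arithmetic groups. \emph{Comment. Math. Helv.} 48 (1973).

\bibitem{Bro} K.~S.~Brown. \emph{Cohomology of groups}. Graduate Texts in Mathematics 87, Springer, 1982.

\bibitem{Br} B.~Br\"uck. Bond thickenings of the simplicial boundary of Outer space. arXiv:2608.04456.

\bibitem{BG} B.~Br\"uck and R.~Gupta. Homotopy type of the complex of free factors of a free group. \emph{Proc. Lond. Math. Soc.} 121 (2020).

\bibitem{BSV} K.-U.~Bux, P.~Smillie and K.~Vogtmann. On the bordification of Outer space. \emph{J. Lond. Math. Soc.} 98 (2018).

\bibitem{CoV} J.~Conant and K.~Vogtmann. On a theorem of Kontsevich. \emph{Algebr. Geom. Topol.} 3 (2003).

\bibitem{CV} M.~Culler and K.~Vogtmann. Moduli of graphs and automorphisms of free groups. \emph{Invent. Math.} 84 (1986).

\bibitem{Fo} J.~Folkman. The homology groups of a lattice. \emph{J. Math. Mech.} 15 (1966).

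\bibitem{Ha} A.~Hatcher. Homological stability for automorphism groups of free groups. \emph{Comment. Math. Helv.} 70 (1995).

\bibitem{HV2} A.~Hatcher and K.~Vogtmann. Rational homology of $\Aut(F_n)$. \emph{Math. Res. Lett.} 5 (1998).

\bibitem{HV} A.~Hatcher and K.~Vogtmann. The complex of free factors of a free group. \emph{Quart. J. Math. Oxford} 49 (1998).

\bibitem{HMNP} Z.~Himes, J.~Miller, S.~Nariman and A.~Putman. The free factor complex and the dualizing module for the automorphism group of a free group. arXiv:2203.03102.

\bibitem{Lo} L.~Lov\'asz. Submodular functions and convexity. In: \emph{Mathematical programming: the state of the art (Bonn, 1982)}, Springer, 1983.

\bibitem{PW} D.~Petersen and R.~D.~Wade. The handlebody group is a virtual duality group. arXiv:2405.15515.

\bibitem{Qu} D.~Quillen. Homotopy properties of the poset of nontrivial $p$-subgroups of a group. \emph{Adv. Math.} 28 (1978).

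\bibitem{Vo90} K.~Vogtmann. Local structure of some $\Out(F_n)$-complexes. \emph{Proc. Edinburgh Math. Soc.} 33 (1990).

\bibitem{Vo24} K.~Vogtmann. The boundary of bordified Outer space. arXiv:2404.11371.

\bibitem{WW} R.~D.~Wade and T.~A.~Wasserman. Cohen--Macaulay complexes, duality groups, and the dualizing module of $\Out(F_N)$. arXiv:2405.05881.

\end{thebibliography}

\end{document}
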